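\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}

\newcommand{\calm}{\mathcal{M}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{Hyperbolic groups that are superrigid for measure equivalence and $W^*$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
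\maketitle

\begin{abstract}
We construct non-elementary torsion-free hyperbolic groups $G$ with two rigidity properties. Every countable group that is measure equivalent to $G$ is virtually isomorphic to $G$, and every countable group whose von Neumann algebra is isomorphic to $L(G)$ is isomorphic to $G$. Both statements follow from a superrigidity theorem for von Neumann equivalence.

Every torsion-free hyperbolic group is a quasiconvex subgroup of such a group $G$. In addition, all free ergodic probability measure-preserving actions of $G$ are determined by their crossed products, up to virtual conjugacy.
\end{abstract}

\section*{Introduction}

A countable group can be observed through its measure-preserving actions, or through its von Neumann algebra. In both settings, a basic problem is to decide how much of the group remains visible.

Following Gromov \cite{Gro93}, countable groups $G$ and $H$ are called \emph{measure equivalent} when they have commuting, free, measure-preserving actions on a standard measure space, each with a fundamental domain of finite positive measure. They are \emph{$W^*$-equivalent} when their von Neumann algebras $L(G)$ and $L(H)$ are isomorphic. The group $G$ is \emph{superrigid for measure equivalence} if every group measure equivalent to $G$ is commensurable to it up to finite kernels. It is \emph{$W^*$-superrigid} if every group $W^*$-equivalent to $G$ is isomorphic to it.

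After the work of Furman on higher rank lattices \cite{Fur99a}, Kida proved superrigidity for measure equivalence for mapping class groups \cite{Kid10} and for certain amalgams of rigid groups \cite{Kid11}. Further examples include $\Out(F_N)$ for $N\ge 3$ \cite{GH} and Higman groups \cite{HH-Higman}; see also \cite{EH} for graph products. The first $W^*$-superrigid groups were generalized wreath products, found by Ioana, Popa and Vaes \cite{IPV}. They were followed, among others, by amalgamated free products \cite{CI}, wreath-like products with property~(T) \cite{CIOS} and direct products \cite{CD}.

All these examples contain amenable subgroups that are not virtually cyclic, so none of them is hyperbolic. The proofs rely on higher rank phenomena, on commuting subgroups, or on amenable subgroups with large normalizers. A hyperbolic group has none of these features, and its von Neumann algebra is solid \cite{Oza}. To our knowledge, it was open whether any non-elementary hyperbolic group is superrigid, in either of the two senses. We answer both questions positively.

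\paragraph*{Main superrigidity theorem.} We write $M^t$ for the amplification of a $\mathrm{II}_1$ factor $M$ by $t>0$. The canonical unitaries of $L(G)$ and $L(H)$ are denoted by $u_g$ and $v_h$.

\begin{theointro}\label{theointro:main}
Every torsion-free hyperbolic group is a quasiconvex subgroup of a non-elementary torsion-free hyperbolic group $G$ with the following properties. Let $H$ be any countable group.
\begin{enumerate}
\item If $H$ is measure equivalent to $G$, then there is a homomorphism $H\to G$ with finite kernel and finite-index image.
\item If $\theta:L(H)\to L(G)^t$ is an isomorphism, then $t=1$. Moreover, there are an isomorphism $\rho:H\to G$, a character $\chi:H\to\mathbb{T}$ and a unitary $w\in L(G)$ such that $\theta(v_h)=\chi(h)w^*u_{\rho(h)}w$ for all $h\in H$.
\end{enumerate}
\end{theointro}

The group $G$ is an HNN extension, with seventeen stable letters and free edge groups, of an arbitrary infinite torsion-free hyperbolic group $V$ with property~(T). We need no information on the groups that are measure equivalent or $W^*$-equivalent to $V$.

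Hyperbolicity alone cannot give such a conclusion. Free groups are measure equivalent to surface groups, and the isomorphism of all free group factors has recently been announced \cite{OAI}. Property~(T) alone does not imply $W^*$-superrigidity either \cite{Zho}.

\paragraph*{Von Neumann equivalence.} Ishan, Peterson and Ruth \cite{IPR} introduced a relation that is implied by both measure equivalence and $W^*$-equivalence. Two countable groups are \emph{von Neumann equivalent} if they have commuting trace-preserving actions on a semifinite von Neumann algebra, and each action admits a projection of finite trace whose translates add up to $1$. Drimbe and Vaes \cite{DV} obtained rigidity results for this relation within classes of direct products and graph products. The two parts of Theorem~\ref{theointro:main} are proved together, through a precise form of the following statement (Theorem~\ref{theo:coupling}).

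\begin{theointro}\label{theointro:vn}
Let $G$ be one of the groups constructed for Theorem~\ref{theointro:main}. Every countable group that is von Neumann equivalent to $G$ has a homomorphism to $G$ with finite kernel and finite-index image.
\end{theointro}

We record some consequences. The last one uses the uniqueness of Cartan subalgebras for hyperbolic groups, due to Popa and Vaes \cite{PV}.

\begin{corintro}\label{corintro}
Let $G$ be as in Theorem~\ref{theointro:vn}, and let $H$ be a countable group.
\begin{enumerate}
\item The factor $L(G)$ has trivial fundamental group, and $\Out(L(G))\simeq\Hom(G,\mathbb{T})$.
\item If $C^*_r(H)\simeq C^*_r(G)$, then $H\simeq G$.
\item Let $G\curvearrowright X$ and $H\curvearrowright Y$ be free ergodic probability measure-preserving actions. Assume that they are stably orbit equivalent, or only that their crossed products are stably isomorphic. Then there is a homomorphism $\rho:H\to G$, with finite kernel and finite-index image, such that $G\curvearrowright X$ is induced from $\rho(H)\curvearrowright Y/\ker\rho$.
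\end{enumerate}
\end{corintro}

\paragraph*{About the proof.} We start from the method used by Horbez and Huang \cite{HH} to classify right-angled Artin groups, which builds on that of Kida \cite{Kid10}. They show that a measure equivalence recognizes the vertex stabilizers of a graph attached to the group. They then recover the edges by asking whether the intersection of two stabilizers fixes finitely many vertices \cite[Section~3.7]{HH}. This turns the measure equivalence into a measurable family of graph isomorphisms. We use the \emph{number} of vertices fixed by such an intersection, and we design $G$ so that these numbers encode its multiplication.

Here is the argument for a self measure equivalence of $G$. Let $T$ be the Bass--Serre tree of the HNN extension. Its vertex stabilizers are recognized by property~(T), as in work of Adams and Spatzier \cite{AS} and Kida \cite{Kid11}. This gives a measurable family of permutations of the vertices of $T$. Among the edge groups are four subgroups of a free group of rank three,
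\[C_1=\langle a,b\rangle,\qquad C_3=\langle a,c\rangle,\qquad C_5=\langle b,c\rangle,\qquad C_7=\langle ab,c\rangle .\]
The fixed set of $C_i$ has $i+1$ vertices, and up to translation no other fixed set has this size. We thus get permutations of each $G/C_i$. The pattern of intersections of the four subgroups assembles these into permutations of $G$, which respect the cosets of $\langle a\rangle$, $\langle b\rangle$ and $\langle ab\rangle$. The identity
\[\langle a\rangle\cap\langle ab\rangle\langle b\rangle=\{1,a\}\]
forces them to commute with right multiplication by $a$, and similarly by $b$. One more edge group is used to spread this property from $\langle a,b\rangle$ to all of $G$. This last step is in the spirit of Popa's arguments with weakly normal subgroups \cite{Pop}.

\paragraph*{Noncommutative tools.} For von Neumann equivalence, the family of permutations becomes a matrix of projections whose rows and columns add up to $1$, that is, a quantum permutation in the sense of Wang \cite{Wan}. We obtain it from a fixed point statement (Proposition~\ref{prop:kazhdan}), whose counterpart for amalgamated free products of von Neumann algebras is due to Ioana, Peterson and Popa \cite{IPP}. The entries of this matrix need not commute a priori, and we have to prove the commutation relations that we use. The manipulations involved are akin to those for quantum automorphisms of finite graphs \cite{Bic,LMR}.

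To pass from self-equivalences of $G$ to an unknown group $H$, we follow the method of Furman \cite{Fur99a}, in the form given by Bader, Furman and Sauer \cite{BFS}. An additional argument is needed to find an abelian subalgebra to which this method applies.

\paragraph*{Open questions.} Our groups split over free subgroups, and the proof depends on this. The following cases are therefore not covered.
\begin{enumerate}
\item Is there an infinite hyperbolic group with property~(T) that satisfies the conclusion of Theorem~\ref{theointro:vn}?
\item Does this conclusion hold for random groups at positive density less than $1/2$?
\end{enumerate}

\paragraph*{Organization of the paper.} Section~\ref{sec:group} constructs $G$ and contains all the group theory that we need. Section~\ref{sec:couplings} sets up couplings and proves the fixed point statement. Self-couplings of $G$ are described in Section~\ref{sec:self}. The results stated above are deduced in Section~\ref{sec:superrigidity}.

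\section{Construction of the groups}\label{sec:group}

In this section we define $G$ and describe the fixed sets of its subgroups in the Bass--Serre tree.

\subsection{Review of facts about hyperbolic groups}

A subgroup $A$ of a group $\Gamma$ is \emph{malnormal} if $A\cap gAg^{-1}=\{1\}$ for all $g\in\Gamma\setminus A$. Free factors are malnormal. Finitely generated subgroups of finitely generated free groups are quasiconvex. Both malnormality and quasiconvexity are transitive. We will use the following facts, where $\Gamma$ is a torsion-free hyperbolic group.

\begin{itemize}
\item[(H1)] Nontrivial elements of $\Gamma$ have cyclic centralizers, and virtually cyclic subgroups of $\Gamma$ are cyclic. Hence a nonabelian subgroup of $\Gamma$, acting by conjugation on $\Gamma\setminus\{1\}$, has only infinite orbits.
\item[(H2)] For every $r\ge 2$, every noncyclic subgroup of $\Gamma$ contains a free group of rank $r$ which is malnormal and quasiconvex in $\Gamma$. The case $r=2$ is \cite[Theorem~C]{Kap99}. The general case follows because $F_2$ has malnormal subgroups of every finite rank, see e.g.\ \cite[Theorem~6.14]{DGO}.
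\item[(H3)] If $x_1,\dots,x_k\in\Gamma$ pairwise do not commute, then $\langle x_1^n,\dots,x_k^n\rangle$ is free and quasiconvex for all large $n$ \cite[Section~5.3]{Gro87}.
\item[(H4)] Let $F\subseteq\Gamma$ be malnormal and quasiconvex. There is a finite set $B\subseteq F\setminus\{1\}$ such that every normal subgroup $N_0$ of $F$ disjoint from $B$ is the intersection of $F$ with the normal closure of $N_0$ in $\Gamma$. This is the Dehn filling theorem \cite{Osi07}, which applies because $\Gamma$ is hyperbolic relative to $F$ \cite[Theorem~7.11]{Bow}.
\item[(H5)] Consider a finite graph of hyperbolic groups whose edge groups are quasiconvex in the adjacent vertex groups. Assume that all sufficiently long segments of the Bass--Serre tree have trivial pointwise stabilizer. Then the fundamental group is hyperbolic, and the vertex groups are quasiconvex in it \cite{BF,Kap01}.
\end{itemize}

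\begin{lemma}\label{lemma:embedding}
Every torsion-free hyperbolic group $\Gamma$ is a quasiconvex subgroup of an infinite torsion-free hyperbolic group with property~(T).
\end{lemma}

\begin{proof}
This is a standard application of small cancellation. Let $V_0$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The group $\Gamma\ast V_0$ is torsion-free and hyperbolic relative to $\Gamma$, and $V_0$ is a non-elementary subgroup containing loxodromic elements. By \cite[Theorem~2.4]{Osi10}, there is a non-elementary torsion-free quotient $V$ of $\Gamma\ast V_0$ such that $\Gamma$ embeds in $V$, the group $V$ is hyperbolic relative to $\Gamma$, and a finite generating set of $\Gamma$ lies in the image of $V_0$. As a quotient of $V_0$, the group $V$ has property~(T). As $\Gamma$ is hyperbolic, so is $V$, and the peripheral subgroup $\Gamma$ is quasiconvex.
\end{proof}

\subsection{The HNN extension}\label{sec:hnn}

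Fix an infinite torsion-free hyperbolic group $V$ with property~(T), and let $I=\{1,3,5,7\}$. By (H2), there is a free subgroup $F\subseteq V$ of rank $36$ which is malnormal and quasiconvex. Write $F=F_0\ast\langle z\rangle$, where $F_0$ is the free product of a rank three group $\langle a,b,c\rangle$ and of sixteen rank two groups $D_{i,k}$, indexed by $i\in I$ and $1\le k\le i$. We define $C_1,C_3,C_5,C_7$ as in the introduction. Any two of them are generated by subsets of a single basis of $\langle a,b,c\rangle$, chosen among
\begin{equation}\label{eq:bases}
\{a,b,c\},\qquad\{a,ab,c\},\qquad\{b,ab,c\}.
\end{equation}
In particular
\begin{equation}\label{eq:intersections}
\begin{gathered}
C_1\cap C_3=\langle a\rangle,\qquad C_1\cap C_5=\langle b\rangle,\qquad C_1\cap C_7=\langle ab\rangle,\\
C_3\cap C_5=C_3\cap C_7=C_5\cap C_7=\langle c\rangle .
\end{gathered}
\end{equation}

We need two more subgroups. Let $X_V$ be a finite generating set of $V$ containing $1$, and let
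\[C_0=\langle\, xz^nx^{-1},\ xaz^na^{-1}x^{-1}\mid x\in X_V\rangle .\]
Since $\langle z\rangle$ is malnormal in $V$, distinct conjugates of $z$ do not commute. So for large $n$, the group $C_0$ is free and quasiconvex by (H3). For large $n$, the normal closure of $z^n$ in $F$ also avoids the finite set given by (H4), by the normal form in $F_0\ast\mathbb{Z}/n\mathbb{Z}$. We fix such an $n$. The normal closure $N$ of $z^n$ in $V$ then satisfies
\begin{equation}\label{eq:N}
C_0\subseteq N\qquad\text{and}\qquad N\cap F_0=\{1\}.
\end{equation}
Finally, (H2) provides a subgroup $D_0\subseteq[C_1,C_1]$ which is isomorphic to $C_0$, and is malnormal and quasiconvex in $V$.

We call $C_0$, $D_0$, the $C_i$ and the $D_{i,k}$ the \emph{marked subgroups}. They are nonabelian, free and quasiconvex in $V$. Those other than $C_0$ are malnormal in $V$. Two subgroups $A,A'\subseteq V$ are \emph{transverse} if $A\cap gA'g^{-1}=\{1\}$ for all $g\in V$.

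\begin{lemma}\label{lemma:marked}
The marked subgroups have the following properties.
\begin{enumerate}
\item Each of the groups $C_0$ and $D_{i,k}$ is transverse to every other marked subgroup.
\item Let $i,j\in I$ be distinct and let $g\in V$. If $C_i\cap gC_jg^{-1}\neq\{1\}$, then $g\in C_iC_j$. In particular, this intersection is conjugate in $C_i$ to the cyclic group $C_i\cap C_j$.
\item The group $D_0$ is transverse to $C_3$, $C_5$ and $C_7$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $C_0$, the first assertion follows from \eqref{eq:N}. For $D_{i,k}$, it holds because $F$ is malnormal and $D_{i,k}$ is a free factor of $F$, with a complementary factor containing all other marked subgroups except $C_0$.

In the second assertion, malnormality of $\langle a,b,c\rangle$ gives $g\in\langle a,b,c\rangle$. In the Cayley tree for a suitable basis from \eqref{eq:bases}, the cosets $C_i$ and $gC_j$ span subtrees. Both contain the axis of any nontrivial element of $C_i\cap gC_jg^{-1}$, so the two cosets meet.

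The third assertion follows from the second, since $\langle a\rangle$, $\langle b\rangle$ and $\langle ab\rangle$ inject into the abelianization of $C_1$.
\end{proof}

\begin{de}\label{de:G}
Choose isomorphisms $C_0\to D_0$ and $C_i\to D_{i,k}$, for $i\in I$ and $1\le k\le i$. We let $G$ be the corresponding HNN extension of $V$, with stable letters $t_0$ and $t_{i,k}$, so that
\[t_0C_0t_0^{-1}=D_0\qquad\text{and}\qquad t_{i,k}C_it_{i,k}^{-1}=D_{i,k}.\]
\end{de}

From now on, $G$ always denotes this group. The following lemma explains the role of $C_0$.

\begin{lemma}\label{lemma:propagation}
Let $R\subseteq G$ be a subgroup containing $C_1$. Assume that $R$ contains every $g\in G$ for which $R\cap gRg^{-1}$ is nonabelian. Then $R=G$.
\end{lemma}

\begin{proof}
The group $R'=t_0^{-1}Rt_0$ contains $C_0$, and it contains every $g$ for which $R'\cap gR'g^{-1}$ is nonabelian. For $x\in X_V$, the intersection $C_0\cap xC_0x^{-1}$ contains the nonabelian group $x\langle z^n,az^na^{-1}\rangle x^{-1}$. Hence $V\subseteq R'$. For every stable letter $t$, the group $V\cap tVt^{-1}$ is nonabelian, so $t\in R'$. Therefore $R'=G$, and $R=G$.
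\end{proof}

\subsection{Fixed sets in the Bass--Serre tree}

Let $T$ be the Bass--Serre tree of $G$. We denote its vertex set by $T^0$, and by $v_0$ the vertex with stabilizer $V$. For every stable letter $t$, we orient the edge between $v_0$ and $t^{-1}v_0$ away from $v_0$, and label it by $t$. Orientations and labels are extended equivariantly. Thus the outgoing edges at $v_0$ labeled by $t_{i,k}$ form a copy of the $V$-set $V/C_i$, and the incoming ones form a copy of $V/D_{i,k}$. The same holds for $t_0$, with $V/C_0$ and $V/D_0$.

For $i\in I$, let
\[S_i=\{v_0\}\cup\{t_{i,k}^{-1}v_0\mid 1\le k\le i\}.\]
A \emph{star of type $i$} is a translate $gS_i$, and its \emph{center} is $gv_0$, the common origin of its edges. The $i$ edges of $S_i$ have distinct labels, and each has stabilizer $C_i$. So $C_i$ is both the setwise and the pointwise stabilizer of $S_i$.

\begin{prop}\label{prop:fixed}
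Let $K\subseteq G$ be a nontrivial subgroup that fixes an edge of $T$. Then the subtree $\Fix(K)$ has one of the following forms.
\begin{itemize}
\item[(A)] It is a union of stars with a common center and pairwise distinct types.
\item[(B)] It is a union of oriented paths of length two, which pairwise meet exactly in their common origin. Each path consists of an edge labeled by $t_0$ followed by an edge labeled by $t_{1,1}$.
\end{itemize}
\end{prop}

\begin{proof}
If $K$ fixes an edge labeled by $t_{i,k}$, then it fixes no other edge at its terminal vertex. Indeed $D_{i,k}$ is malnormal and transverse to the other marked subgroups.

Assume first that $K$ fixes no edge labeled by $t_0$. As $\Fix(K)$ is connected, all its edges then have the same origin. With each edge, $K$ fixes the whole star that contains it. Malnormality of the groups $C_i$ allows at most one star of each type, and we get (A).

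Assume now that $K$ fixes an edge $e$ labeled by $t_0$. As $C_0$ is transverse to the other marked subgroups, every fixed edge at the origin of $e$ is outgoing and labeled by $t_0$. As $D_0\subseteq C_1$, the group $K$ fixes an outgoing edge labeled by $t_{1,1}$ at the terminal vertex of $e$. It fixes no third edge there, because $D_0$ and $C_1$ are malnormal and $D_0$ is transverse to all remaining marked subgroups. This gives (B).
\end{proof}

\begin{cor}\label{cor:hyperbolic}
The group $G$ is torsion-free and hyperbolic, and $V$ is quasiconvex in $G$.
\end{cor}

\begin{proof}
Finite subgroups fix a vertex of $T$, so they are trivial. By Proposition~\ref{prop:fixed}, segments of length five have trivial pointwise stabilizer, and (H5) applies.
\end{proof}

\begin{lemma}\label{lemma:stars}
Let $i\in I$.
\begin{enumerate}
\item Every vertex outside $S_i$ has an infinite $C_i$-orbit.
\item If a nontrivial subgroup of $G$ fixes exactly $i+1$ vertices, then these form a star of type $i$.
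\item If a nontrivial element stabilizes two stars $Z,Z''$ of type $i$ and a star of another type, then $Z=Z''$.
\item For each $j\in I$, let $Z_j$ be a star of type $j$. Assume that each of the tuples $(Z_1,Z_3)$, $(Z_1,Z_5)$ and $(Z_3,Z_5,Z_7)$ has a nontrivial stabilizer. Then there is a unique $h\in G$ such that $Z_j=hS_j$ for all $j\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K\subseteq C_i$ have finite index. By \eqref{eq:intersections}, some nontrivial element of $K$ fixes stars of two different types. Its fixed set has the form (A), and hence so does $\Fix(K)$. As $K$ is not cyclic, Lemma~\ref{lemma:marked}(2) shows that $S_i$ is the only star in $\Fix(K)$.

(2) The fixed subtree has $i$ edges. In case (B), the number of edges is even or infinite. In case (A), it is a sum of distinct elements of $I$. If this sum has at least two terms, it is even or at least $9$. So the fixed subtree is a single star.

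(3) The fixed set of this element has the form (A).

(4) By Proposition~\ref{prop:fixed}, the four stars have the same center. After a translation, we can assume that $Z_j=h_jS_j$ with $h_j\in V$ and $h_1=1$. By Lemma~\ref{lemma:marked}(2), the cosets $C_1$, $h_3C_3$ and $h_5C_5$ pairwise meet. They span subtrees of the Cayley tree of $\langle a,b,c\rangle$ for the basis $\{a,b,c\}$, so they have a common element by the Helly property. After another translation, we can assume that $h_1=h_3=h_5=1$. Then $h_7C_7h_7^{-1}$ has nontrivial intersection with $C_3\cap C_5=\langle c\rangle\subseteq C_7$, and malnormality gives $h_7\in C_7$. Uniqueness holds because $C_1\cap C_3\cap C_5=\{1\}$.
\end{proof}

\section{Von Neumann couplings: background and complements}\label{sec:couplings}

All von Neumann algebras below are nonzero and have separable predual. Sums of positive elements are taken in the strong topology. Given a normal trace $\Tr$ and positive elements $x,y$, we write $\Tr(xy)$ for $\Tr(x^{1/2}yx^{1/2})\in[0,\infty]$. This expression is symmetric, and it is additive and normal in each variable.

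\subsection{Fundamental elements}

Let $\calm$ be a von Neumann algebra with a faithful normal trace $\Tr$, and let $\beta$ be a trace-preserving action of a countable group $H$ on $\calm$. A \emph{fundamental element} for $\beta$ is a positive element $q\in\calm$ such that $\sum_{h\in H}\beta_h(q)=1$. If there is one of finite trace, then $\Tr$ is semifinite. We denote by $\calm^\beta$ the algebra of fixed points.

\begin{lemma}\label{lemma:trace}
Assume that $\beta$ has a fundamental element $q$.
\begin{enumerate}
\item The formula $\tau_\beta(x)=\Tr(qx)$ defines a faithful normal trace on $\calm^\beta$, which does not depend on $q$. It is invariant under all trace-preserving automorphisms of $\calm$ that commute with $\beta$.
\item If $y\ge 0$ and $\sum_h\beta_h(y)$ is bounded, then $\tau_\beta\bigl(\sum_h\beta_h(y)\bigr)=\Tr(y)$. In particular, all fundamental elements have trace $\tau_\beta(1)$.
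\item A positive element of finite trace which is fixed by an infinite subgroup of $H$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q'$ be a fundamental element and let $x\in\calm^\beta$. Then
\[\Tr(q\cdot x^*x)=\sum_h\Tr\bigl(\beta_h(q')\cdot xqx^*\bigr)=\sum_h\Tr\bigl(q'\cdot x\beta_h^{-1}(q)x^*\bigr)=\Tr(q'\cdot xx^*).\]
So $\tau_\beta$ is a normal trace and is independent of $q$. The invariance follows, since an automorphism commuting with $\beta$ permutes the fundamental elements. If $x\ge 0$ and $\tau_\beta(x)=0$, then $xq=0$. Hence $x\beta_h(q)=0$ for all $h$, and $x=0$.

For the second assertion, we have $\sum_h\Tr(q\beta_h(y))=\sum_h\Tr(\beta_h^{-1}(q)y)=\Tr(y)$.

For the third, let $x\ge 0$ be fixed by an infinite subgroup $K$. The terms of the sum $\Tr(x)=\sum_h\Tr(x\beta_h(q))$ are constant on the cosets $Kh$. If the sum is finite, they all vanish.
\end{proof}

\begin{de}
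A \emph{coupling} between $G$ and a countable group $H$ consists of a von Neumann algebra $\calm$, a faithful normal trace $\Tr$, and commuting trace-preserving actions $\alpha$ of $G$ and $\beta$ of $H$, each having a fundamental element of finite trace. It is a \emph{self-coupling} if $H=G$.
\end{de}

In \cite{IPR}, the fundamental elements are required to be projections; allowing positive elements is convenient for amplifications. Separability is no restriction, as one can pass to the subalgebra generated by the $(G\times H)$-translates of the two fundamental elements. A measure equivalence on a space $\Sigma$ gives the coupling $L^\infty(\Sigma)$.

\subsection{Invariant families}

Until the end of Section~\ref{sec:self}, we fix a self-coupling $(\calm,\Tr,\alpha,\beta)$ of $G$ and a fundamental element $q$ for $\beta$. The trace $\tau_\beta$ is then finite and $\alpha$-invariant.

\begin{de}
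Let $K\subseteq G$ be a subgroup and let $\Omega$ be a countable $G$-set. A \emph{$K$-family over $\Omega$} is a family $(x_\omega)_{\omega\in\Omega}$ of positive elements of $\calm$ such that
\[\sum_{\omega}x_\omega\le 1,\qquad\beta_g(x_\omega)=x_{g\omega}\quad(g\in G),\qquad\alpha_k(x_\omega)=x_\omega\quad(k\in K).\]
\end{de}

When $\calm=L^\infty(\Sigma)$, a $K$-family of projections with sum $1$ is a measurable map $\Sigma\to\Omega$ which is $K$-invariant for the first action and equivariant for the second. These families replace the invariant maps of \cite{HH}.

If $x^1,\dots,x^n$ are $K$-families over $\Omega_1,\dots,\Omega_n$, then the elements
\begin{equation}\label{eq:product}
mm^*,\qquad\text{where } m=(x^1_{\omega_1})^{1/2}\cdots(x^n_{\omega_n})^{1/2},
\end{equation}
form a $K$-family over $\Omega_1\times\dots\times\Omega_n$. This is seen by summing over $\omega_n$ first, then over $\omega_{n-1}$, and so on.

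\begin{lemma}\label{lemma:vanishing}
Let $K\subseteq G$ be an infinite subgroup and let $\Omega$ be a countable $G$-set.
\begin{enumerate}
\item Every $K$-family over $\Omega$ vanishes at the points whose $G$-stabilizer is finite.
\item Let $(y_\omega)_{\omega\in\Omega}$ be positive elements of $\calm^\beta$ with bounded sum, such that $\alpha_k(y_\omega)=y_{k\omega}$ for all $k\in K$. Then $y_\omega=0$ whenever the orbit $K\omega$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x_\omega)$ be a $K$-family. If $\omega$ has finite stabilizer, then $\sum_g\beta_g(x_\omega)$ is bounded. So $x_\omega$ has finite trace by Lemma~\ref{lemma:trace}(2), and it vanishes by Lemma~\ref{lemma:trace}(3) applied to $\alpha$. For the second assertion, the function $\omega\mapsto\tau_\beta(y_\omega)$ is summable and $K$-invariant, and $\tau_\beta$ is faithful.
\end{proof}

\subsection{Taking advantage of property (T)}

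Let $G$ act by automorphisms on a countable forest $Y$. We denote by $d$ the path metric on its vertex set $Y^0$, with $d=\infty$ between distinct components. We fix a vertex $o$.

\begin{prop}\label{prop:kazhdan}
Let $K\subseteq G$ be a subgroup with property~(T). Let $x\in\calm$ be a nonzero positive element such that $s=\sum_{g\in G}\beta_g(x)$ is at most $1$. Assume that
\[\hat x=\sum_{g\,:\,d(o,go)<\infty}\beta_g(x)\]
is fixed by $\alpha(K)$. Then there is a nonzero $K$-family over $Y^0$ whose sum is at most $s$.
\end{prop}

\begin{proof}
The element $s$ is a sum of $\beta$-translates of $\hat x$, so it is fixed by $\alpha(K)$. Let $\calc$ be the convex hull of $\{\alpha_k(x)\mid k\in K\}$. Every $y\in\calc$ satisfies $\sum_g\beta_g(y)=s$, and therefore has finite trace. For $y\in\calc$ and $\varphi\in\ell^\infty(Y^0)$, let
\[y[\varphi]=\sum_{g\in G}\varphi(go)\beta_g(y).\]
The map $\varphi\mapsto y[\varphi]$ is linear, positive and equivariant for $\beta$, and it sends $1$ to $s$.

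\medskip
\noindent\emph{Step 1: an invariant vector.} Let $0<r<1$, and for $v\in Y^0$ let $\varphi_v=r^{d(v,\cdot)}$, with $r^\infty=0$. The kernel $r^{d}$ is positive definite \cite{Haa}. So there is a Hilbert space $\calh$, spanned by unit vectors $\xi_v$ with $\langle\xi_v,\xi_w\rangle=r^{d(v,w)}$. For $y\in\calc$, we let
\[J(y)=\sum_{g\in G}\beta_g(y)q^{1/2}\otimes\xi_{go}\ \in\ L^2(\calm,\Tr)\otimes\calh .\]
The row operator $(\beta_g(y)^{1/2})_{g\in G}$ is a contraction. So the partial sum over a finite set $E\subseteq G$ has squared norm at most $\sum_{g\in E}\Tr(q\beta_g(y))$, and the series converges unconditionally. Pairing the second factor with $\xi_v$ gives
\begin{equation}\label{eq:coefficient}
(1\otimes\xi_v^*)J(y)=y[\varphi_v]\,q^{1/2}.
\end{equation}
For $y,y'\in\calc$, the element $y'[\varphi_o]\,y$ is of trace class, and we deduce that
\[\langle J(y),J(y')\rangle=\sum_g\Tr\bigl(q\,\beta_g(y'[\varphi_o]\,y)\bigr)=\sum_g\Tr\bigl(\beta_g^{-1}(q)\,y'[\varphi_o]\,y\bigr)=\Tr\bigl(y'[\varphi_o]\,y\bigr).\]
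This is unchanged when $\alpha_k$ is applied to both $y$ and $y'$. Hence $J(y)\mapsto J(\alpha_k(y))$ defines a unitary representation of $K$ on the closed span of $J(\calc)$, with cyclic vector $J(x)$.

As $r$ tends to $1$, the element $x[\varphi_o]$ increases to $\hat x$. So for every $k\in K$,
\[\langle J(\alpha_k(x)),J(x)\rangle\longrightarrow\Tr(\hat x\,\alpha_k(x))=\Tr(\hat xx).\]
The limit is finite, at least $\Tr(x^2)>0$, and independent of $k$. By property~(T), we can fix $r$ so that the representation has a nonzero invariant vector. As $J(x)$ is cyclic, its projection $\eta$ to the invariant vectors is nonzero. This projection lies in the closed convex hull of the orbit of $J(x)$, so there are $y_n\in\calc$ with $J(y_n)\to\eta$.

Let $\Phi(\varphi)$ be the weak-$*$ limit of $y_n[\varphi]$ along a fixed nonprincipal ultrafilter. The map $\Phi:\ell^\infty(Y^0)\to\calm$ is linear, positive and equivariant, and $\Phi(1)=s$. For $k\in K$, we also have $J(\alpha_k(y_n))\to\eta$, so \eqref{eq:coefficient} yields
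\[\Phi(\varphi_v)\,q^{1/2}=(1\otimes\xi_v^*)\eta=\alpha_k(\Phi(\varphi_v))\,q^{1/2}\qquad\text{for all }v\in Y^0.\]
In particular the elements $\Phi(\varphi_v)$ are not all zero. Applying $\beta_g$ to this identity at $g^{-1}v$, we get $\bigl(\Phi(\varphi_v)-\alpha_k(\Phi(\varphi_v))\bigr)\beta_g(q)=0$ for all $g$. Thus every $\Phi(\varphi_v)$ is fixed by $\alpha(K)$.

\medskip
\noindent\emph{Step 2: extracting a family.} In this step, every edge of $Y$ is considered with both orientations. Let $e$ be an edge from $v$ to $w$, and let $\bar e$ be its reverse. Let $Y_e$ be the half-tree of vertices that are closer to $w$ than to $v$, and let $\psi_e=\varphi_w\mathbf{1}_{Y_e}$. We have
\begin{equation}\label{eq:half-trees}
(1-r^2)\psi_e=\varphi_w-r\varphi_v,\qquad r\psi_e=\varphi_v\mathbf{1}_{Y_e},\qquad\varphi_w=\psi_e+r\psi_{\bar e}.
\end{equation}
By the first identity, $\Phi(\psi_e)$ is fixed by $\alpha(K)$. Define
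\[x_v=\Phi(\varphi_v)-r\sum_{e\text{ starting at }v}\Phi(\psi_e).\]
By the second identity, keeping finitely many terms of the sum gives $\Phi(\varphi_v\mathbf{1}_A)\ge 0$, where $A$ is the complement of the corresponding half-trees in the component of $v$. So $x_v$ is well defined and positive, as a decreasing limit of such elements. It is fixed by $\alpha(K)$, and $\beta_g(x_v)=x_{gv}$.

Let $E\subseteq Y^0$ be finite. For $v\in E$, remove from the component of $v$ the half-trees $Y_e$ that start at $v$ and meet $E$. The resulting sets $A_v$ are pairwise disjoint. Therefore $\sum_{v\in E}x_v\le\Phi\bigl(\sum_{v\in E}\varphi_v\mathbf{1}_{A_v}\bigr)\le s$. So $(x_v)$ is a $K$-family with sum at most $s$.

Assume that $x_v=0$ for all $v$. The third identity in \eqref{eq:half-trees} then gives $\Phi(\psi_e)=r\sum_{e'}\Phi(\psi_{e'})$, where $e'\neq\bar e$ ranges over the edges starting at the terminal vertex of $e$. By induction, for all $v$ and all $n\ge 1$,
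\[\Phi(\varphi_v)=r^n\sum_e\Phi(\psi_e),\]
where $e$ ranges over the last edges of the geodesics of length $n$ starting at $v$. These functions $\psi_e$ are at most $1$ and have disjoint supports. So $\Phi(\varphi_v)\le r^ns$ for every $n$, and $\Phi(\varphi_v)=0$ for every $v$. This contradicts Step~1.
\end{proof}

\begin{cor}\label{cor:free}
Let $K\subseteq G$ be an infinite subgroup with property~(T). Every $K$-family vanishes at the points whose $G$-stabilizer is a free group.
\end{cor}

\begin{proof}
Let $(x_\omega)$ be a $K$-family, and suppose that $x_\omega\neq 0$ at a point whose stabilizer $C$ is free. Let $q_C$ be the sum of the $\beta_h(q)$, where $h$ ranges over representatives of the cosets $Ch$. The element $x=x_\omega^{1/2}q_Cx_\omega^{1/2}$ satisfies $\sum_{g\in C}\beta_g(x)=x_\omega$, and therefore $\sum_{g\in G}\beta_g(x)\le 1$.

Let $Y$ be the forest with vertex set $G$ in which $g$ is joined to $g\gamma$, for every $\gamma$ in a fixed basis of $C$. With $o=1$, we have $\hat x=x_\omega$. Proposition~\ref{prop:kazhdan} gives a nonzero $K$-family over the free $G$-set $G$, contradicting Lemma~\ref{lemma:vanishing}(1).
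\end{proof}

\section{Rigidity of self-couplings}\label{sec:self}

This section proves the following theorem. For $\calm=L^\infty(\Sigma)$, its conclusion amounts to a $(G\times G)$-equivariant map $\Sigma\to G$.

\begin{theo}\label{theo:self}
Every self-coupling $(\calm,\Tr,\alpha,\beta)$ of $G$ contains a unique projection $e$ which is a fundamental element for $\beta$ and satisfies $\alpha_g\beta_g(e)=e$ for all $g\in G$.
\end{theo}

Such a projection is also a fundamental element for $\alpha$, since $\alpha_g(e)=\beta_g^{-1}(e)$.

\subsection{Recognition of vertex stabilizers}

\begin{prop}\label{prop:vertices}
There are projections $p_{v,w}\in\calm$, for $v,w\in T^0$, such that
\[\sum_{w}p_{v,w}=1,\qquad\sum_vp_{v,w}=1,\qquad\alpha_g\beta_h(p_{v,w})=p_{gv,hw}\quad(g,h\in G).\]
\end{prop}

\begin{proof}
Fix $v\in T^0$. Its stabilizer $G_v$ is infinite and has property~(T). The stabilizer of an ordered pair of distinct vertices fixes an edge, so it is free. Let $(x_w)$ and $(x'_w)$ be two $G_v$-families over $T^0$. By Corollary~\ref{cor:free} applied to the product family \eqref{eq:product}, the elements $x_w$ and $x'_{w'}$ have orthogonal supports whenever $w\neq w'$.

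Let $p_{v,w}$ be the supremum of the support projections of $x_w$, over all $G_v$-families. For fixed $v$, these projections are pairwise orthogonal. The definition is canonical, so $\alpha_g\beta_h(p_{v,w})=p_{gv,hw}$. The projection $s=1-\sum_wp_{v,w}$ is fixed by $\beta$ and by $\alpha(G_v)$. If $s\neq 0$, we apply Proposition~\ref{prop:kazhdan} with $Y=T$ and $x=sqs$, so that $\hat x=s$. We get a nonzero $G_v$-family with sum at most $s$, contrary to the definition of the $p_{v,w}$. Hence $\sum_wp_{v,w}=1$.

Exchanging $\alpha$ and $\beta$, we obtain projections $p'_{v,w}$ with the same equivariance and with $\sum_vp'_{v,w}=1$. Fix $v$, and for $u\in T^0$ let
\[y_u=\sum_wp_{v,w}\,p'_{u,w}\,p_{v,w}.\]
These elements lie in $\calm^\beta$, add up to $1$, and satisfy $\alpha_k(y_u)=y_{ku}$ for $k\in G_v$. Since $G_v$ is not virtually free, every $u\neq v$ has an infinite $G_v$-orbit. By Lemma~\ref{lemma:vanishing}(2), we get $p_{v,w}p'_{u,w}=0$ for $u\neq v$. So $p_{v,w}\le p'_{v,w}$, and the opposite inequality holds by symmetry.
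\end{proof}

\subsection{Recognition of stars}

Let $Z,Z'\subseteq T^0$ be finite sets of the same cardinality $n$. We define $P_{Z,Z'}$ as the spectral projection, for the eigenvalue $n$, of
\[\sum_{v\in Z}\sum_{w\in Z'}p_{v,w}.\]
This definition is symmetric in the two actions, and $\alpha_g\beta_h(P_{Z,Z'})=P_{gZ,hZ'}$. In the commutative case, $(p_{v,w})$ is a measurable family of permutations of $T^0$, and $P_{Z,Z'}$ is the set where $Z$ is sent to $Z'$. The next proof is where we count the vertices fixed by an intersection of vertex stabilizers.

\begin{prop}\label{prop:stars}
Let $Z$ be a star of type $i$. Then $\sum_{Z'}P_{Z,Z'}=1$, where $Z'$ ranges over the stars of type $i$.
\end{prop}

\begin{proof}
Let $K$ be the stabilizer of $Z$, and let $n=i+1$. For $w\in T^0$, consider the projection $Q_w=\sum_{v\in Z}p_{v,w}$.

We first show that the $Q_w$ commute. Fix $v,v'\in Z$, and for $u\in T^0$ let
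\[y_u=\sum_{w,w'}p_{v,w}\,p_{v',w'}\,p_{u,w}\,p_{v',w'}\,p_{v,w}.\]
These elements lie in $\calm^\beta$, add up to $1$, and satisfy $\alpha_k(y_u)=y_{ku}$ for $k\in K$. By Lemmas~\ref{lemma:vanishing}(2) and~\ref{lemma:stars}(1), we have $p_{v,w}p_{v',w'}p_{u,w}=0$ for all $u\notin Z$. Summing over $v\in Z$ and $u\notin Z$ gives $Q_wp_{v',w'}(1-Q_w)=0$. So $Q_w$ commutes with $p_{v',w'}$ for every $v'\in Z$, and hence with $Q_{w'}$.

The commuting projections $Q_w$ add up to $n$. Therefore $P_{Z,Z'}=\prod_{w\in Z'}Q_w$, and these projections add up to $1$ when $Z'$ ranges over all subsets of $T^0$ of cardinality $n$. Moreover
\begin{equation}\label{eq:outside}
Q_wP_{Z,Z'}=0\qquad\text{for }w\notin Z'.
\end{equation}

Assume that $P_{Z,Z'}\neq 0$. We must show that $Z'$ is a star of type $i$. The projections $P_{Z,Z''}$ form a $K$-family over the subsets $Z''$ of cardinality $n$. By Lemma~\ref{lemma:vanishing}(1), the setwise stabilizer of $Z'$ is infinite, and so is its pointwise stabilizer $K'$.

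Let $w$ be a vertex fixed by $K'$, and let $O$ be the $G$-orbit of the pair $(Z',w)$. Each set $Z''$ is the first coordinate of at most $n!$ elements of $O$. Hence the elements
\[y'_u=\sum_{(Z'',w'')\in O}P_{Z,Z''}\,p_{u,w''}\,P_{Z,Z''}\qquad(u\in T^0)\]
have sum at most $n!$. They lie in $\calm^\beta$ and satisfy $\alpha_k(y'_u)=y'_{ku}$ for $k\in K$. As before, $y'_u=0$ for $u\notin Z$. So $(1-Q_w)P_{Z,Z'}=0$, and \eqref{eq:outside} gives $w\in Z'$.

Thus $Z'$ is exactly the set of vertices fixed by $K'$. By Lemma~\ref{lemma:stars}(2), it is a star of type~$i$.
\end{proof}

\subsection{From stars to group elements}

\begin{prop}\label{prop:elements}
There are projections $U_{g,h}\in\calm$, for $g,h\in G$, such that
\[\sum_hU_{g,h}=1,\qquad\sum_gU_{g,h}=1,\qquad\alpha_k\beta_l(U_{g,h})=U_{kg,lh},\]
and such that $U_{g,h}\le P_{gS_i,hS_i}$ for all $i\in I$.
\end{prop}

\begin{proof}
Fix $g\in G$. For a star $Z$ of type $i$, write $P^i_Z=P_{gS_i,Z}$. By Proposition~\ref{prop:stars}, this is a $gC_ig^{-1}$-family of projections with sum $1$.

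Let $i\neq j$. The group $g(C_i\cap C_j)g^{-1}$ is infinite, so Lemma~\ref{lemma:vanishing}(1) applies to products \eqref{eq:product} of the families $P^i$ and $P^j$. If $P^i_ZP^j_{Z'}P^i_{Z''}\neq 0$, then the triple $(Z,Z',Z'')$ has an infinite stabilizer, and $Z=Z''$ by Lemma~\ref{lemma:stars}(3). This means that $P^i_ZP^j_{Z'}(1-P^i_Z)=0$. So the four families $P^1,P^3,P^5,P^7$ commute.

Assume that $P^1_{Z_1}P^3_{Z_3}P^5_{Z_5}P^7_{Z_7}\neq 0$. The groups $C_1\cap C_3$, $C_1\cap C_5$ and $C_3\cap C_5\cap C_7$ are infinite. By Lemma~\ref{lemma:vanishing}(1) again, the stars $Z_j$ satisfy the assumption of Lemma~\ref{lemma:stars}(4). So $Z_j=hS_j$ for all $j$, for a unique $h\in G$. Therefore the projections
\[U_{g,h}=\prod_{i\in I}P_{gS_i,hS_i}\]
satisfy $\sum_hU_{g,h}=1$. Their definition is symmetric in the two actions, so $\sum_gU_{g,h}=1$ as well. The other properties are immediate.
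\end{proof}

\begin{prop}\label{prop:multiplication}
For all $g,h\in G$ and all $k\in C_1$, one has $U_{gk,hk}=U_{g,h}$.
\end{prop}

\begin{proof}
Say that a subset $A\subseteq G$ is \emph{respected} if
\[U_{g,h}U_{g',h'}\neq 0\quad\text{and}\quad g^{-1}g'\in A\qquad\Longrightarrow\qquad h^{-1}h'\in A.\]
For $i\in I$, the subgroup $C_i$ is respected. Indeed, if $gS_i=g'S_i$, then $P_{gS_i,hS_i}$ and $P_{g'S_i,h'S_i}$ are orthogonal unless $hS_i=h'S_i$. The set $G\setminus\{1\}$ is respected, because $U_{g,h}U_{g',h}=0$ for $g\neq g'$. An intersection of respected sets is respected.

A product $AB$ of respected sets is also respected. To see this, let $x\in A$ and $y\in B$, and write
\[U_{g,h}U_{gxy,h''}=\sum_{h'}U_{g,h}U_{gx,h'}U_{gxy,h''}.\]
If the left-hand side is nonzero, then so is some term on the right. For this term, $h^{-1}h'\in A$ and $(h')^{-1}h''\in B$.

By \eqref{eq:intersections}, the subgroups $\langle a\rangle$, $\langle b\rangle$ and $\langle ab\rangle$ are respected. In the free group $\langle a,b\rangle$, the equation $(ab)^m=a^lb^{l'}$ only has the solutions $m=l=l'\in\{0,1\}$. Hence
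\[\{a\}=\bigl(\langle a\rangle\cap\langle ab\rangle\langle b\rangle\bigr)\setminus\{1\}\qquad\text{and}\qquad\{b\}=\bigl(\langle b\rangle\cap\langle a\rangle\langle ab\rangle\bigr)\setminus\{1\}\]
are respected. For $k\in\{a,b\}$, the projection $U_{g,h}$ is thus orthogonal to all $U_{gk,h'}$ with $h'\neq hk$, so $U_{g,h}\le U_{gk,hk}$. Both sides add up to $1$ when $h$ varies, so they are equal. The proposition follows, as $a$ and $b$ generate $C_1$.
\end{proof}

\subsection{A uniqueness statement, and conclusion}

\begin{lemma}\label{lemma:uniqueness}
Let $K\subseteq G$ be a nonabelian subgroup. Let $e,e'$ be projections which are fundamental elements for $\beta$, and are fixed by $\alpha_k\beta_k$ for all $k\in K$. Then $e=e'$.
\end{lemma}

\begin{proof}
The function $h\mapsto\Tr(e\beta_h(e'))$ on $G$ has sum $\Tr(e)<\infty$. Applying $\alpha_k\beta_k$ shows that it is invariant under conjugation by $K$. By (H1) and Corollary~\ref{cor:hyperbolic}, it vanishes outside $\{1\}$. So $e\le e'$, and $e=e'$ by symmetry.
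\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:self}]
The projection $e=U_{1,1}$ is a fundamental element for $\beta$. Let $R$ be the group of all $g\in G$ such that $\alpha_g\beta_g(e)=e$. It contains $C_1$ by Proposition~\ref{prop:multiplication}. For any $g\in G$, the projection $\alpha_g\beta_g(e)$ is also a fundamental element for $\beta$, and it is fixed by $\alpha_k\beta_k$ for all $k\in gRg^{-1}$. If $R\cap gRg^{-1}$ is nonabelian, Lemma~\ref{lemma:uniqueness} therefore shows that $g\in R$. By Lemma~\ref{lemma:propagation}, we have $R=G$. Uniqueness is given by Lemma~\ref{lemma:uniqueness}.
\end{proof}

\section{Superrigidity}\label{sec:superrigidity}

\subsection{Couplings with an arbitrary group}

We now prove the precise form of Theorem~\ref{theointro:vn}.

\begin{theo}\label{theo:coupling}
Let $(\calm,\Tr,\alpha,\beta)$ be a coupling between $G$ and a countable group $H$. There exist a homomorphism $\rho:H\to G$, with finite kernel and finite-index image, and a projection $f\in\calm$ which is a fundamental element for $\alpha$, such that $\alpha_{\rho(h)}\beta_h(f)=f$ for all $h\in H$. In addition
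\begin{equation}\label{eq:index}
\tau_\alpha(1)=\Tr(f)\qquad\text{and}\qquad\tau_\beta(1)=\frac{[G:\rho(H)]}{|\ker\rho|}\Tr(f).
\end{equation}
\end{theo}

\begin{proof}
Let $p$ and $q$ be fundamental elements for $\alpha$ and $\beta$.

\medskip
\noindent\emph{Step 1: a self-coupling.} For $n\in\{2,3\}$, let $\calm_n$ be the algebra of fixed points for the diagonal action of $H$ on the $n$-fold tensor power of $\calm$. This action has a fundamental element, obtained by placing $q$ in one factor. Lemma~\ref{lemma:trace} gives a faithful normal trace $\Tr_n$ on $\calm_n$, which is invariant under the action of $G^n$.

The element $\sum_h\beta_h(p)\otimes\beta_h(q)$ of $\calm_2$ is fundamental for $G\times\{1\}$. By Lemma~\ref{lemma:trace}(2), its trace is $\Tr(p)\Tr(q)<\infty$. The same holds with the two factors exchanged, so $\calm_2$ is a self-coupling of $G$. Likewise, $\sum_h\beta_h(p)\otimes\beta_h(q)\otimes\beta_h(p)$ is a fundamental element of finite trace for the action of $G\times\{1\}\times G$ on $\calm_3$.

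Let $e\in\calm_2$ be the projection given by Theorem~\ref{theo:self}, and let $e_g=(\alpha_g\otimes\id)(e)$. Then
\[\sum_ge_g=1,\qquad(\alpha_k\otimes\alpha_l)(e_g)=e_{kgl^{-1}},\qquad(\beta_h\otimes\beta_h)(e_g)=e_g.\]
By uniqueness, $e$ is fixed by the flip of the two tensor factors. So the flip sends $e_g$ to $e_{g^{-1}}$.

\medskip
\noindent\emph{Step 2: an abelian subalgebra.} Write $e_g^{ij}\in\calm_3$ for the copy of $e_g$ placed in the factors $i$ and $j$. The element $e^{12}e^{23}e^{12}$ is fundamental for $G\times\{1\}\times G$, so it has finite trace by Lemma~\ref{lemma:trace}(2). The function
\[k\longmapsto\Tr_3\bigl(e^{12}e^{23}e_k^{13}e^{23}e^{12}\bigr)\]
is therefore summable on $G$. The diagonal action of $G$ shows that it is invariant under conjugation, so it vanishes outside $\{1\}$ by (H1). Hence $e^{12}e^{23}=e^{12}e^{23}e^{13}$. Applying $\alpha_g\otimes\id\otimes\alpha_k^{-1}$, we get
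\begin{equation}\label{eq:cocycle}
e_g^{12}e_k^{23}=e_g^{12}e_k^{23}e_{gk}^{13}\qquad\text{for all }g,k\in G.
\end{equation}
For $g\neq g'$, it follows that
\[e_g^{12}e_k^{23}e_{g'}^{12}=\bigl(e_g^{12}e_k^{23}e_{gk}^{13}\bigr)\bigl(e_{g'}^{12}e_k^{23}e_{g'k}^{13}\bigr)^*=0.\]
So $e_g^{12}$ and $e_k^{23}$ commute for all $g,k\in G$.

Let $\omega,\omega'$ be normal functionals on $\calm$. Applying $\omega\otimes\id\otimes\omega'$, we see that $(\omega\otimes\id)(e_g)$ commutes with $(\id\otimes\omega')(e_k)$. By Step~1, the latter element equals $(\omega'\otimes\id)(e_{k^{-1}})$. Hence the self-adjoint set of all elements $(\omega\otimes\id)(e_g)$ generates an abelian von Neumann algebra $\cala\subseteq\calm$. The relations of Step~1 show that $\cala$ is invariant under $\alpha$ and $\beta$. All left and right slices of $e_g$ lie in $\cala$, so $e_g\in\cala\ovt\cala$ by the slice map theorem.

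\medskip
\noindent\emph{Step 3: the homomorphism.} We can now argue as in \cite{Fur99a,BFS}. Write $\cala=L^\infty(\Omega)$ for a standard probability space $\Omega$, on which $G\times H$ acts by nonsingular transformations. The partition $(e_g)$ defines a measurable map $\Psi:\Omega\times\Omega\to G$. By Step~1 and \eqref{eq:cocycle}, the identities
\[\Psi(gx,y)=g\Psi(x,y),\qquad\Psi(hx,hy)=\Psi(x,y),\qquad\Psi(x,y)\Psi(y,x')=\Psi(x,x')\]
hold almost everywhere, for all $g\in G$ and $h\in H$. By Fubini's theorem, there is a point $x_0$ such that $\psi=\Psi(\cdot,x_0)$ satisfies
\[\psi(gx)=g\psi(x)\qquad\text{and}\qquad\Psi(x,y)=\psi(x)\psi(y)^{-1}\]
almost everywhere. The $H$-invariance of $\Psi$ says that $\psi(hx)^{-1}\psi(x)$ is essentially constant in $x$. Let $\rho(h)$ be its value. Then $\psi(hx)=\psi(x)\rho(h)^{-1}$, so $\rho$ is a homomorphism. The indicator function $f$ of $\psi^{-1}(1)$ is a fundamental element for $\alpha$, and it is fixed by all $\alpha_{\rho(h)}\beta_h$.

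By Lemma~\ref{lemma:trace}(2), we have $\Tr(f)=\tau_\alpha(1)<\infty$. As $f$ is nonzero and fixed by $\beta(\ker\rho)$, Lemma~\ref{lemma:trace}(3) shows that $\ker\rho$ is finite. The projection
\[f'=\sum_{g\in\rho(H)}\alpha_g(f)=\frac{1}{|\ker\rho|}\sum_{h\in H}\beta_h(f)\]
lies in $\calm^\beta$, and $\tau_\beta(f')=\Tr(f)/|\ker\rho|$. Its $\alpha$-translates, indexed by $G/\rho(H)$, add up to $1$. Since $\tau_\beta$ is finite and $\alpha$-invariant, the index of $\rho(H)$ is finite and \eqref{eq:index} holds.
\end{proof}

\subsection{Application to measure equivalence and $W^*$-equivalence}

\begin{proof}[Proof of Theorem~\ref{theointro:main}]
Embed the given hyperbolic group in a group $V$ as in Lemma~\ref{lemma:embedding}, and let $G$ be as in Definition~\ref{de:G}. By Corollary~\ref{cor:hyperbolic}, the group $G$ is torsion-free and hyperbolic, and the embedding is quasiconvex. Assertion~1 is Theorem~\ref{theo:coupling} for $\calm=L^\infty(\Sigma)$.

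Let now $\theta:L(H)\to L(G)^t$ be an isomorphism. It defines a Hilbert $L(G)$-$L(H)$-bimodule $\calh$, of dimension $t$ over $L(G)$ and $1/t$ over $L(H)$. Equip $\calm=B(\calh)$ with its usual trace. Let $\alpha_g$ and $\beta_h$ be the conjugations by the unitaries $\xi\mapsto u_g\xi$ and $\xi\mapsto\xi v_h^*$.

As a representation of $G$, the space $\calh$ is the range of an equivariant projection $E$ on some $\ell^2(G)^n$. If $p_0$ is the projection onto $(\mathbb{C}\delta_1)^n$, then $Ep_0E$ is a fundamental element for $\alpha$, of trace $t$. In the same way, $\beta$ has a fundamental element of trace $1/t$. So $\calm$ is a coupling, and Theorem~\ref{theo:coupling} provides $\rho$ and $f$.

As $L(H)$ is a factor, $H$ has no nontrivial finite normal subgroup, so $\rho$ is injective. Then \eqref{eq:index} reads
\[t=\Tr(f)\qquad\text{and}\qquad 1/t=[G:\rho(H)]\,\Tr(f).\]
Here $\Tr(f)$ is a positive integer. Hence $t=1$, the map $\rho$ is an isomorphism, and $f$ has rank one.

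We now have $\calh=L^2(L(G))$, with $L(H)$ acting on the right through $\theta$. Let $w$ be a unit vector in the range of $f$. The vectors $u_gw$ are orthonormal. So $ww^*\in L^1(L(G))$ has the same Fourier coefficients as $1$, and $w$ is a unitary of $L(G)$. The invariance of $f$ gives scalars $\chi(h)\in\mathbb{T}$ such that $w\,\theta(v_h)=\chi(h)u_{\rho(h)}w$. This identity forces $\chi$ to be a character, which proves assertion~2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corintro}]
(1) The fundamental group is trivial by Theorem~\ref{theointro:main}(2). When $\theta$ is an automorphism of $L(G)$, the previous proof can be run with Theorem~\ref{theo:self} in place of Theorem~\ref{theo:coupling}, so that $\rho=\id$. Thus $\theta$ is, up to an inner automorphism, of the form $u_g\mapsto\chi(g)u_g$. If such an automorphism is implemented by a unitary, then the moduli of the Fourier coefficients of this unitary are invariant under conjugation. By (H1) the unitary is scalar, and $\chi=1$.

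(2) The algebra $C^*_r(G)$ has a unique tracial state \cite{dlH}. So an isomorphism with $C^*_r(H)$ preserves the canonical traces, and extends to the von Neumann algebras.

(3) As $G$ is a non-elementary hyperbolic group, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy \cite{PV}. By \cite{FM}, a stable isomorphism of the crossed products therefore yields a stable orbit equivalence of the actions. By \cite[Theorem~3.3]{Fur99b}, there is then a measure equivalence coupling $\Sigma$ with equivariant identifications $X\simeq H\backslash\Sigma$ and $Y\simeq G\backslash\Sigma$, up to normalizing the measures.

Theorem~\ref{theo:coupling} gives a homomorphism $\rho$ and a fundamental domain for $G\curvearrowright\Sigma$ which is invariant under all pairs $(\rho(h),h)$. This identifies $\Sigma$ with $G\times Y$, where $G$ acts by left translation on the first factor and $h\cdot(g,y)=(g\rho(h)^{-1},hy)$. The $G$-action on the quotient by $H$ is precisely the action induced from $\rho(H)\curvearrowright Y/\ker\rho$.
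\end{proof}

\end{document}
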